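\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Defin}{Definition}
\theoremstyle{definition}
\newtheorem{rema}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{{\rm Avg}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\bmo}{{\rm BMO}}
\newcommand{\bl}{{\rm BL}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Vlasov equation with logarithmic interaction]{On the global well-posedness of the 1D Vlasov equation with Riesz and logarithmic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q83; 35Q31; 76B03}
\keywords{Vlasov--Riesz system, global regularity, uniqueness of weak solutions, BMO, critical layer}

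\begin{document}

\begin{abstract}
The global theory of the Vlasov--Poisson system rests on the fact that a bounded density generates an almost Lipschitz force. This fails for every interaction more singular than Coulomb's. Global regularity for large data and uniqueness of weak solutions have remained open for such interactions. We settle both questions in dimension one for all Riesz interactions, attractive or repulsive, up to and including the critical logarithmic one, whose force is the Hilbert transform of the density. As an application we derive the vorticity defect equation from the 2D Euler equations near the Couette flow. The proof relies on a logarithmic estimate, in BMO with respect to time, for the integral of the force gradient along trajectories.
\end{abstract}

\maketitle

\section{Introduction}

We study a collisionless gas on $\Omega=\R$ or $\Omega=\T=\R/2\pi\mathbb Z$, governed by
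\begin{equation}\label{V}
\left\{
\begin{array}{l}
\partial_tf+v\,\partial_xf+F\,\partial_vf=0,\qquad (x,v)\in\Omega\times\R,\ t>0,\\[2pt]
F=K\ast\rho,\qquad \rho=\rho_f=\int_\R f\,dv,\\[2pt]
f_{\mid t=0}=f_0.
\end{array}\right.
\end{equation}
The unknown $f$ is the distribution function, $\rho$ is the density and $F$ is the force. The model kernels on the line are the Riesz kernels
\begin{equation}\label{riesz}
K(x)=\pm\frac{\sgn x}{|x|^{\alpha}},\qquad 0\le\alpha\le1 .
\end{equation}
The value $\alpha=0$ gives the Vlasov--Poisson system. For $\alpha=1$ the potential is logarithmic and $F$ is a multiple of the Hilbert transform of $\rho$. This is the one-dimensional case of the pure Manev potential $(-\Delta)^{-1/2}\rho$. The field $(v,F)$ is divergence free, so its flow, when it exists, preserves the Lebesgue measure of the phase space.

For the Coulomb interaction, classical solutions are global in dimensions one, two and three \cite{Io,UO,Pf,Sc,LP}. The work in these papers goes into bounding the density. The force is then log-Lipschitz, and regularity propagates as it does for the 2D Euler equations. The uniqueness theorem of Loeper \cite{Lo} has the same basis. So do its extensions \cite{Mi,CISS} to densities whose $L^p$ norms grow slowly with $p$. Uniqueness for rougher densities is largely open; see Iacobelli \cite{Ia}, who proves non-uniqueness for the one-dimensional system with a forcing term.

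Much less is known beyond the Coulomb singularity. Smooth solutions exist locally in time. This was proved for the Manev potential by Illner, Victory, Dukes and Bobylev \cite{IVDB}, and for more singular ones by Choi and Jeong \cite{CJ} and Chaub \cite{Cha}. Some attractive models in higher dimension blow up \cite{BDIV,CJ}. As far as we know, neither global regularity for general large data nor uniqueness of bounded weak solutions has been obtained for any Riesz interaction more singular than Coulomb's, in any dimension. The obstruction is visible on \eqref{riesz}. A bounded density only gives a force in $C^{1-\alpha}$ when $0<\alpha<1$, and in $\bmo$ when $\alpha=1$. In the latter case a full derivative separates the conserved quantities from the Cauchy--Lipschitz theory.

The logarithmic case also arises in fluid mechanics. Consider the 2D Euler equations on $\T\times\R$ near the Couette flow $(y,0)$:
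\begin{equation}\label{euler}
\partial_t\omega+y\,\partial_x\omega+u\cdot\nabla\omega=0,\qquad
u=(-\partial_y,\partial_x)\,\tfrac1{4\pi}\ln(\cosh y-\cos x)\ast\omega .
\end{equation}
A perturbation of amplitude $\delta$ in a layer of width $\delta$ becomes nonlinear at times of order $1/\delta$. This suggests writing
\begin{equation}\label{scal}
\omega(t,x,y)=\delta\,f^\delta(\delta t,x,y/\delta).
\end{equation}
Formally, $f^\delta$ tends to a solution of \eqref{V} with $K(x)=\frac1{4\pi}\cot\frac x2$. This is the vorticity defect equation, obtained by matched asymptotics by Balmforth, del-Castillo-Negrete and Young \cite{BCY}. The regime \eqref{scal} is that of the cat's eye flows of Lin and Zeng \cite{LZ}, and it lies outside the scope of the inviscid damping theory \cite{BM}. Yudovich's theorem \cite{Yu} provides $f^\delta$ for each $\delta$, but its stability estimate degenerates as $\delta\to0$.

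Our approach shares a feature with the one which Bernicot and Keraani \cite{BK} introduced for the 2D Euler equations with unbounded vorticity. They replace the supremum norm by a norm of mean oscillation type. They then show that the flow costs only a logarithm in this norm, by cutting into Whitney pieces and measuring the thin layers with the help of incompressibility. One logarithm is what Gronwall's lemma can absorb. We too use a norm of mean oscillation type, in the time variable, for the function
$$
t\longmapsto\int_0^t\partial_xF(t',X(t'))\,dt',
$$
where $X$ is a trajectory. If the kernel is truncated at a scale $\eps$, we find that the local $\bmo$ norm of this function is $O(\ln\frac1\eps)$, although $\partial_xF$ may be as large as $1/\eps$.

We first fix the class of kernels and of solutions.

\begin{Defin}
A kernel is admissible if $K=k+K_1$, where $K_1$ is bounded, $K_1'$ belongs to every $H^\ell(\Omega)$, and $k$ is odd, supported in $[-1,1]$, smooth away from $0$, and satisfies
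\begin{equation}\label{adm}
|k^{(j)}(x)|\le C|x|^{-1-j}\quad(0\le j\le3),\qquad \int_0^\infty x\,|(xk)''|\,dx\le C .
\end{equation}
On $\T$ the function $k$ is periodized. We denote by $\Y$ the space of real functions $f\in L^\infty(\Omega\times\R)$ such that
$$
\mu(f):=\iint(1+|v|^3)|f|\,dxdv<\infty .
$$
A weak solution is a function $f\in L^\infty_{\rm loc}(\R_+,\Y)$, weakly continuous in time, which solves \eqref{V} in the sense of distributions.
\end{Defin}

The kernels \eqref{riesz} and $\frac1{4\pi}\cot\frac x2$ are admissible. Convolution with $k$ is taken as a principal value and is bounded on $L^p$ for $1<p<\infty$. If $f\in\Y$ then $\rho\in L^1\cap L^4$, so the product $Ff$ is well defined. No sign is imposed on $f$. We measure distances with the bounded Lipschitz norm
$$
\|g\|_\bl:=\sup\big\{\langle g,\theta\rangle:\ \theta\in C_c^\infty,\ |\theta|\le1,\ |\nabla\theta|\le1\big\}.
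$$

Our main result reads as follows.

\begin{Theo}\label{main}
Let $K$ be admissible and $f_0\in\Y$.
\begin{enumerate}
\item The system \eqref{V} has a unique global weak solution. For every $T>0$, two solutions satisfy
$$
\sup_{t\le T}\|f(t)-\tilde f(t)\|_\bl\le C_T\|f_0-\tilde f_0\|_\bl^{\beta},
$$
where $C_T,\beta>0$ depend only on $K$, $T$ and the size of the data in $\Y$.
\item If $f_0$ has compact support and belongs to $H^\ell$ for an integer $\ell\ge3$, then $f(t)$ has compact support, $f\in L^\infty_{\rm loc}(\R_+,H^\ell)$, and
\begin{equation}\label{double}
\|\nabla f(t)\|_{L^\infty}+\|f(t)\|_{H^2}\le\exp(C_0e^{C_0t}),\qquad\forall\,t\ge0,
\end{equation}
with $C_0=C_0(K,f_0)$. In particular, data in $C^\infty_c$ give global smooth solutions.
\end{enumerate}
\end{Theo}

The same estimates justify the defect equation.

\begin{Theo}\label{limit}
Let $f_0\in\Y$ with $\Omega=\T$, and let $0<\delta\le1$. Let $\omega$ be the Yudovich solution of \eqref{euler} with datum $\delta f_0(x,y/\delta)$, and define $f^\delta$ by \eqref{scal}. Let $f$ be the solution of \eqref{V} with $K=\frac1{4\pi}\cot\frac x2$. For every $T>0$ there are $C_T,\beta>0$, independent of $\delta$, such that
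$$
\sup_{t\le T}\|f^\delta(t)-f(t)\|_\bl\le C_T\,\delta^\beta .
$$
\end{Theo}

Let us comment on these statements.

\begin{rema}
For the kernels \eqref{riesz}, the equation is invariant under $f\mapsto\lambda^{1-\alpha}f(t,\lambda x,\lambda v)$. The conserved $L^\infty$ norm is therefore critical for $\alpha=1$, as it is for the vorticity in the 2D Euler equations. It is supercritical for more singular kernels, about which we claim nothing. The proof is also specific to dimension one.
\end{rema}

\begin{rema}
The density of a function in $\Y$ need not belong to any $L^p$ with $p>4$. Thus, even for the Vlasov--Poisson system, the uniqueness statement is not covered by the criteria of \cite{Lo,Mi,CISS}. Both theorems apply to patches, that is, to characteristic functions of bounded sets. For data as in the second part of Theorem \ref{main}, the $L^2$ norm of $f$ is conserved, so $f^\delta(t)\to f(t)$ strongly in $L^2$.
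\end{rema}

\begin{rema}
The central estimate is Theorem \ref{log} below. It is not a consequence of the composition theorem of \cite{BK}; what we borrow is the choice of a mean oscillation norm. The use of $\bmo$ matters, since passing to the supremum norm costs a second logarithm, which Gronwall's lemma cannot absorb.

Integrating the force along trajectories goes back to Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sc}. It was used to gain derivatives for a given force by Champagnat and Jabin \cite{ChJ}. Our comparison of a weak solution with the truncated dynamics is a form of the Alekseev--Gr\"obner formula, set on the space of measures in the spirit of Mischler and Mouhot \cite{MM}.
\end{rema}

Section 2 collects the functional tools, and Section 3 contains the logarithmic estimate. Theorems \ref{main} and \ref{limit} are proved in Sections 4 and 5. We write $A\lesssim B$ for $A\le CB$. The constants $C$ and $c$ depend only on $K$ and on bounds for the $L^1\cap L^\infty$ norms of the distribution functions involved. Constants $C_T$ may also depend on $T$ and on bounds for $\mu$ on $[0,T]$.

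\section{Functional spaces}

Let $\HH$ be a real Hilbert space with norm $\|\cdot\|$, and let $\av_I$ denote the mean over a time interval $I$.

\begin{Defin}
For functions of time with values in $\HH$, we set
$$
\osc_I(\eta):=\big(\av_I\|\eta-\av_I\eta\|^2\big)^{1/2},\qquad
\|\eta\|_{\bmo_s}:=\sup_{|I|\le s}\osc_I(\eta),
$$
$$
[\varphi]_I:=\Big(\frac1{|I|}\int_I\|\varphi\|^2+|I|\int_I\|\varphi'\|^2\Big)^{1/2}.
$$
\end{Defin}

The last quantity is the scale invariant $H^1$ norm. It satisfies
\begin{equation}\label{holder}
\sup_I\|\varphi\|\lesssim[\varphi]_I,\qquad
\|\varphi(t)-\varphi(t')\|\le\Big(\frac{|t-t'|}{|I|}\Big)^{1/2}[\varphi]_I,
\end{equation}
and $[\varphi\psi]_I\lesssim[\varphi]_I[\psi]_I$ for scalar functions. The derivatives of the elements of $H^1_0(I)$ are exactly the $L^2$ functions with zero mean. Hence, for absolutely continuous $\eta$,
\begin{equation}\label{dual}
\osc_I(\eta)\simeq\sup\Big\{\Big|\int_I\langle\eta',\varphi\rangle\Big|:\ \varphi\in H^1_0(I,\HH),\ [\varphi]_I\le1\Big\}.
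\end{equation}
Cutting $\varphi$ with a partition of unity, we deduce that
\begin{equation}\label{doubling}
\|\eta\|_{\bmo_{12s}}\lesssim\|\eta\|_{\bmo_s}.
\end{equation}

These norms are useful because they control second order equations.

\begin{Prop}\label{ode}
Let $L\ge1$, and let $\mathcal A(t)$ be a measurable family of operators on $\HH$ with $\|\mathcal A(t)\|\lesssim e^{2L}$. Assume that
\begin{equation}\label{form}
\Big|\int_I\langle\mathcal A\psi,\varphi\rangle\,dt\Big|\lesssim L\,[\psi]_I[\varphi]_I
\end{equation}
whenever $|I|\le c/L$, $\psi\in H^1(I,\HH)$ and $\varphi\in H^1_0(I,\HH)$. Then every solution of $\xi''=\mathcal A\xi$ satisfies
$$
\|\xi(t)\|+\|\xi'(t)\|\lesssim L^3e^{CL|t-t'|}\big(\|\xi(t')\|+\|\xi'(t')\|\big).
$$
\end{Prop}

\begin{proof}
Put $\eta=\xi'$ and $\tau=c'/L$, with $c'\le c/2$ small. By \eqref{dual} and \eqref{form}, if $|I|\le2\tau$ and $t\in I$, then
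\begin{equation}\label{oscb}
\osc_I(\eta)\lesssim L[\xi]_I\lesssim L\|\xi(t)\|+L\Big(|I|\int_I\|\eta\|^2\Big)^{1/2}.
\end{equation}
For an interval $J$ of length $\tau$, set
$$
y_J=(\av_J\|\eta\|^2)^{1/2},\qquad \mathcal E_J=y_J+\tau^{-1}\sup_J\|\xi\| .
$$
If $J$ and $J'$ are adjacent, then
$$
y_{J'}\lesssim y_J+\osc_{J\cup J'}(\eta)\lesssim \mathcal E_J+c'y_{J'},\qquad
\sup_{J'}\|\xi\|\le\sup_J\|\xi\|+\tau y_{J'}.
$$
For $c'$ small this gives $\mathcal E_{J'}\le C\mathcal E_J$.

It remains to compare $\mathcal E_J$ with pointwise values. Let $t\in J$, and let $J=I_0\supset I_1\supset\cdots$ be the dyadic subintervals containing $t$. By \eqref{oscb},
$$
\|\av_{I_{n+1}}\eta-\av_{I_n}\eta\|\lesssim\osc_{I_n}(\eta)\lesssim L\|\xi(t)\|+c'2^{-n/2}y_J .
$$
We stop at the first $n$ for which $2^{-n}\le e^{-2L}$. On this last interval, the bound on $\|\mathcal A\|$ shows that $\eta$ varies by at most $C\tau(\|\xi(t)\|+\tau y_J)$. Summing these $O(L)$ terms, we get
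$$
\big|\,y_J-\|\eta(t)\|\,\big|\lesssim L^2\|\xi(t)\|+c'y_J .
$$
Once $c'$ is fixed small enough, it follows that
$$
L^{-2}\mathcal E_J\lesssim\|\xi(t)\|+\|\eta(t)\|\lesssim L\,\mathcal E_J .
$$
We conclude by joining $t'$ to $t$ with $O(1+L|t-t'|)$ adjacent intervals.
\end{proof}

We also need two classical facts on velocity averages. First, for $f\in\Y$, $\mu=\mu(f)$ and $R\ge1$,
\begin{equation}\label{mom}
\Big\|\int|f|dv\Big\|_{L^4}\lesssim\mu^{\frac14},\quad
\Big\|\int v^2|f|dv\Big\|_{L^{4/3}}\lesssim\mu^{\frac34},\quad
\Big\|\int_{|v|>R}|f|dv\Big\|_{L^2}\lesssim\frac{\mu^{\frac12}}R .
\end{equation}
The first two bounds follow by cutting the integral at an optimal velocity, and the third from the Cauchy--Schwarz inequality. The second fact is the averaging lemma of DiPerna and Lions \cite{DL}. We prove the form we need, following Bouchut and Desvillettes \cite{BD}.

\begin{Lemm}\label{aver}
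Let $|n|\ge1$, and let $u\in L^1\cap L^2$ solve $\partial_tu+invu=\partial_vg+h$ on $(0,T)\times\R$. If $w(v)$ is Lipschitz and $|w|\le1$, then
$$
\Big\|\int uw\,dv\Big\|_{L^2(0,T)}\lesssim
\frac{\|u(0)\|_{L^2}+\|u\|_{L^2}+\|g\|_{L^2}}{|n|^{1/4}}
+\frac{\|h\|_{L^2}+\|w'\|_{L^\infty}\|g\|_{L^2}}{|n|^{3/4}} .
$$
\end{Lemm}

\begin{proof}
By approximation we may assume that $w$ has compact support. With $\lambda=|n|^{1/2}$,
$$
u(t)=e^{-(\lambda+inv)t}u(0)+\int_0^te^{-(\lambda+inv)\sigma}(\lambda u+\partial_vg+h)(t-\sigma)\,d\sigma .
$$
By Plancherel's theorem, the first term contributes at most $C|n|^{-1/2}\|u(0)\|_{L^2}$. The same theorem and the Cauchy--Schwarz inequality give, for any $\nu$ and $q$,
$$
\Big\|\int_0^t\nu(\sigma)\int e^{-inv\sigma}q(t-\sigma,v)\,dv\,d\sigma\Big\|_{L^2_t}\lesssim|n|^{-\frac12}\|\nu\|_{L^2}\|q\|_{L^2}.
$$
After an integration by parts in $v$, we apply this with $(\nu,q)$ equal to $(\lambda e^{-\lambda\sigma},uw)$, $(n\sigma e^{-\lambda\sigma},gw)$ and $(e^{-\lambda\sigma},hw-gw')$.
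\end{proof}

\section{The logarithmic estimate}

Let $\chi$ be smooth and even, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $0<\eps\le1$ we set
$$
k_\eps(x)=\chi(x/\eps)k(x),\qquad K_\eps=k_\eps+K_1 .
$$
The kernels $k_\eps$ satisfy \eqref{adm} uniformly, and they define uniformly bounded operators on $L^p$, $1<p<\infty$. Since $k$ is odd,
\begin{equation}\label{symb}
|\widehat{(k-k_\eps)}(n)|\lesssim\min(1,\eps|n|).
\end{equation}
The system \eqref{V} with the smooth kernel $K_\eps$ is globally well posed in both time directions \cite{Do}. We call it the truncated system.

In this section, $f$ is defined for all $t\in\R$, is bounded in $L^1\cap L^\infty$, and is transported by the flow of $(v,F)$, where
\begin{equation}\label{force}
F=K_\eps\ast\rho_f+G,\qquad |G|+|\partial_xG|\le1 .
\end{equation}
The additional force $G(t,x)$ is measurable in $t$ and $C^1$ in $x$. We label each trajectory $X_z(t)$ by its position $z$ in phase space at some reference time, and we write $f_*$ for the value of $f$ at that time. Finally,
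$$
a_z(t):=\partial_xF(t,X_z(t)),\qquad \Gamma_z(t):=\int_0^ta_z(t')\,dt' .
$$

\begin{Theo}\label{log}
There is $c>0$ such that the following holds for all $\eps$ and all $L\ge1+\ln\frac1\eps$.
\begin{enumerate}
\item For every $z$, one has $\|\Gamma_z\|_{\bmo_{c/L}}\lesssim L$.
\item Let $m\ge|f_*|$ be a weight with $\|m\|_{L^1\cap L^\infty}\lesssim1$. Then the operators
$$
\mathcal B(t)\psi(z)=\int K_\eps'\big(X_{z'}(t)-X_z(t)\big)\psi(z')f_*(z')\,dz'
$$
satisfy \eqref{form} on $\HH=L^2(m\,dz)$ for $|I|\le c/L$.
\end{enumerate}
\end{Theo}

\begin{proof}
Set $A(s)=\sup_z\|\Gamma_z\|_{\bmo_s}$. In the first three steps we fix an interval $I$ of length $s\le1$, write $[\,\cdot\,]=[\,\cdot\,]_I$ and $A=A(6s)$, and assume that
\begin{equation}\label{boot}
sA\le c_0
\end{equation}
for a small absolute constant $c_0$. This assumption is removed in Step 4. We denote by $3I$ the interval concentric with $I$ of length $3s$. On the torus, trajectories are lifted to $\R$.

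\subsection*{Step 1} We show that two trajectories which meet separate almost linearly. Call $\kappa$ a \emph{test kernel} if it is smooth, odd, supported in $[-3s,3s]$, and satisfies the bounds \eqref{adm} with a fixed constant.

\begin{Lemm}\label{jacobi}
Let $a$ be a time translate of one of the functions $a_z$. Let $\xi''=a\xi$ with $\xi(0)=0$ and $\xi'(0)=1$, and put $\gamma(t)=\xi(t)-t$. Then, for $0<r\le3s$, $|t|\le3s$ and every test kernel $\kappa$,
\begin{equation}\label{gam}
\big(\av_{[-r,r]}|\gamma'|^2\big)^{\frac12}\lesssim Ar,\qquad
|\gamma(t)|\lesssim At^2,\qquad
\Big|\int\kappa''\gamma\Big|\lesssim A .
\end{equation}
\end{Lemm}

\begin{proof}[Proof of Lemma \ref{jacobi}]
Write $\|h\|_r^2=\av_{[0,r]}|h|^2$, and let $\Theta(t)=\int_t^r\gamma'$. The product $\xi\Theta$ vanishes at both ends of $[0,r]$, and
$$
[\xi\Theta]_{[0,r]}\lesssim r^2\|\xi'\|_r\|\gamma'\|_r .
$$
Since $\gamma'(0)=0$, an integration by parts and \eqref{dual} yield
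$$
r\|\gamma'\|_r^2=\int_0^ra\,\xi\Theta\lesssim Ar^2(1+\|\gamma'\|_r)\|\gamma'\|_r .
$$
By \eqref{boot}, we get $\|\gamma'\|_r\lesssim Ar$. Negative times are treated in the same way. This proves the first bound, and the second follows by integration.

For the third one, let $p(t)=t\kappa(t)$. Then
$$
\int\kappa''\gamma=\int\kappa\gamma''=\int ap+\int a\kappa\gamma .
$$
The function $p$ is even and compactly supported, so it is a superposition of tents:
$$
p(t)=\int_0^{3s}(r-|t|)_+\,p''(r)\,dr .
$$
By \eqref{dual}, the integral of $a$ against the tent $(r-|t|)_+$ is $O(Ar)$. Hence $|\int ap|\lesssim A\int_0^{3s}r|p''|\,dr\lesssim A$.

Next, $|(\kappa\gamma)'|\lesssim A+|\gamma'|/|t|$. Summing the first bound in \eqref{gam} over dyadic values of $r$ gives $\int_{-3s}^{3s}|\gamma'|^2t^{-2}dt\lesssim A^2s$. Therefore $[\kappa\gamma]_{[-3s,3s]}\lesssim As\lesssim1$, and $|\int a\kappa\gamma|\lesssim A$ by \eqref{dual}.
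\end{proof}

Suppose now that $X_z$ and $X_{z'}$ meet at time $t_0$, with relative velocity $V=\dot X_{z'}(t_0)-\dot X_z(t_0)$. Consider the trajectories which leave the same point at time $t_0$ with velocity $\dot X_z(t_0)+\sigma$. Their derivatives $\xi_\sigma$ with respect to $\sigma$ are as in Lemma \ref{jacobi}. Thus
\begin{equation}\label{pair}
(X_{z'}-X_z)(t_0+t)=\int_0^V\xi_\sigma(t)\,d\sigma=V\big(t+\gamma(t)\big),\qquad|t|\le3s .
\end{equation}
This function $\gamma$ is an average of functions satisfying \eqref{gam}, so it satisfies \eqref{gam} too. In particular, $|\gamma(t)|\le|t|/2$ if $c_0$ is small.

\subsection*{Step 2} We estimate the effect of one crossing. Let $\varphi\in H^1_0(I)$ and $\psi\in H^1(I)$ be scalar, and extend them continuously by constants outside $I$. Let $M$ be the Hardy--Littlewood maximal operator, and let
$$
H_*g(t_0)=\sup_{r>0}\Big|\int_{|t|>r}\frac{g(t_0+t)}t\,dt\Big|
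$$
be the maximal Hilbert transform. Both are bounded on $L^2(\R)$ \cite{St}. We set
$$
\varphi^\sharp:=[\varphi]+s\,(H_*\varphi'+M\varphi'),
$$
and we define $\psi^\sharp$ likewise. Then
\begin{equation}\label{sharp}
\av_{3I}(\varphi^\sharp)^2\lesssim[\varphi]^2,\qquad \av_{3I}(\psi^\sharp)^2\lesssim[\psi]^2 .
\end{equation}

\begin{Lemm}\label{cross}
If $X_z$ and $X_{z'}$ meet at $t_0\in3I$ with relative velocity $V\ne0$, then
$$
\Big|\int_Ik_\eps'(X_{z'}-X_z)\,\varphi\psi\,dt\Big|\lesssim\frac{\varphi^\sharp(t_0)\,\psi^\sharp(t_0)}{sV^2}.
$$
Here $k_\eps$ is not periodized.
\end{Lemm}

\begin{proof}[Proof of Lemma \ref{cross}]
Take $t_0=0$, so that $I\subset[-2s,2s]$. Let $\vartheta$ be an even cutoff, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. The bounds \eqref{adm} are scale invariant, so
$$
\kappa(t)=Vk_\eps(Vt)\,\vartheta(t/s)
$$
is a test kernel, uniformly in $V$, $\eps$ and $s$. On $I$, Taylor's formula and \eqref{pair} give
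$$
V^2k_\eps'(X_{z'}-X_z)=\kappa'+\kappa''\gamma+O(\gamma^2/t^4).
$$
We integrate each of the three terms against $\varphi\psi$.

The last term is $O(A^2)$ and contributes $O(A^2s[\varphi][\psi])$. For the middle one, we use \eqref{gam} and \eqref{holder}:
$$
\Big|\int\kappa''\gamma\,\varphi\psi\Big|
\lesssim|(\varphi\psi)(0)|\,\Big|\int\kappa''\gamma\Big|+[\varphi\psi]\int_{-3s}^{3s}\frac A{|t|}\Big(\frac{|t|}s\Big)^{\frac12}dt
\lesssim A[\varphi][\psi].
$$
By \eqref{boot}, both contributions are $O([\varphi][\psi]/s)$.

The first term gives $-\int\kappa\varphi'\psi-\int\kappa\psi'\varphi$. With $p=t\kappa$ we have $p(0)=0$ and $\int_0^\infty|p'|\le\int_0^\infty r|p''|\,dr\lesssim1$. Therefore
$$
\Big|\int\kappa\varphi'\Big|=\Big|\int_0^\infty p'(r)\int_{|t|>r}\frac{\varphi'(t)}t\,dt\,dr\Big|\lesssim H_*\varphi'(0).
$$
Moreover, by \eqref{holder},
$$
\int|\kappa\varphi'|\,|\psi-\psi(0)|\lesssim[\psi]\int_{-3s}^{3s}\frac{|\varphi'(t)|}{(s|t|)^{1/2}}\,dt\lesssim[\psi]\,M\varphi'(0).
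$$
Thus $|\int\kappa\varphi'\psi|\lesssim[\psi]\varphi^\sharp(0)/s$. The other integral is estimated by exchanging $\varphi$ and $\psi$.
\end{proof}

\subsection*{Step 3} We sum over the pairs $(z,z')$, using the preservation of the Lebesgue measure. We sort the pairs into three classes, each symmetric in $z$ and $z'$. To each pair we attach a symmetric weight $W(z,z')$ which controls
$$
\mathcal I:=\Big|\int_Ik_\eps'(X_{z'}-X_z)\,\varphi\psi\,dt\Big| .
$$
Since $|F|\lesssim\eps^{-1}$, relative velocities vary by $O(\eps^{-1})$ on $3I$.

\smallskip
$\bullet$ {\it Case 1: the relative velocity $V_0$ at the center of $I$ satisfies $|V_0|\ge\eps^{-3}$.} With $x=X_{z'}-X_z$, write
$$
V_0\,k_\eps'(x)=\frac d{dt}k_\eps(x)+(V_0-\dot x)\,k_\eps'(x).
$$
An integration by parts gives $\mathcal I\lesssim\eps^{-3}|V_0|^{-1}[\varphi][\psi]\le[\varphi][\psi]$. We take $W=1$, so that $\int Wm(z')\,dz'\lesssim1$.

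On the torus, this argument applies directly to the periodized kernel. For all the other pairs we expand that kernel as a sum over the lifts of $X_{z'}$. From now on a pair includes the choice of a lift, and $dz'$ includes the sum over the lifts.

\smallskip
$\bullet$ {\it Case 2: $|V_0|<\eps^{-3}$ and the trajectories meet at some $t_0\in3I$.} By \eqref{pair}, distinct trajectories meet only once in $3I$. Since $k_\eps$ vanishes on $[-\eps,\eps]$, we may discard the pairs for which $|V|<\eps/4$. For the others we take $W=1/(sV^2)$, and Lemma \ref{cross} gives
$$
\mathcal I\lesssim W\varphi^\sharp(t_0)\psi^\sharp(t_0).
$$
Fix $z$. The label $z'$ is obtained by pulling back the point $(X_z(t_0),\dot X_z(t_0)+V)$ with the flow. Its derivatives with respect to $t_0$ and $V$ are the pull-backs of the vectors $(-V,0)$ and $(0,1)$. As the flow preserves area, $dz'=|V|\,dV\,dt_0$. Consequently, for every $g\ge0$,
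\begin{equation}\label{count2}
\int_{\text{Case 2}}W\,g(t_0)\,dz'\le\frac1s\int_{3I}g\,dt_0\int_{\eps/4\le|V|\le C\eps^{-3}}\frac{dV}{|V|}\lesssim L\,\av_{3I}\,g .
\end{equation}

\smallskip
$\bullet$ {\it Case 3: $|V_0|<\eps^{-3}$ and the trajectories do not meet in $3I=[t_-,t_+]$.} We take $W=\int_I|k_\eps'(X_{z'}-X_z)|\,dt$, so that $\mathcal I\lesssim W[\varphi][\psi]$. No cancellation is needed here, because these particles occupy a thin layer of the phase space.

Indeed, fix $z$ and $t\in I$, and suppose for instance that $x=X_{z'}(t)-X_z(t)>0$. By \eqref{pair} and the intermediate value theorem, there are trajectories $P_\pm$ which meet $X_z$ at time $t_\pm$ and $X_{z'}$ at time $t$. Their velocities relative to $X_z$ at $t_\pm$ have modulus at most $2|x|/s$. The functions $X_{z'}-P_\pm$ are positive at $t_\pm$ and vanish at $t$. Applying \eqref{pair} at the meeting time $t$, we find
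$$
\dot P_+(t)<\dot X_{z'}(t)<\dot P_-(t).
$$
For $x<0$ the inequalities are reversed. In both cases
$$
|\dot X_{z'}(t)-\dot X_z(t)|\le Y(t,x):=\sum_\pm\int_{|\sigma|\le2|x|/s}\big|(\xi_\sigma^\pm)'(t-t_\pm)\big|\,d\sigma,
$$
where $\xi^\pm_\sigma$ are the functions of \eqref{pair} attached to $X_z$ at time $t_\pm$. They do not depend on $z'$, and \eqref{gam} gives $\int_IY(t,x)\,dt\lesssim|x|$. Using again that the flow preserves area, we obtain
\begin{equation}\label{count3}
\int_{\text{Case 3}}W\,dz'\lesssim\int_{\eps\le|x|\le1}\frac1{x^2}\int_IY(t,x)\,dt\,dx\lesssim L .
\end{equation}
In other words, each Whitney interval of $\R\setminus\{0\}$ contributes $O(1)$, and only $O(L)$ of them meet the support of $k_\eps$.

\smallskip
We now collect the three cases. The contributions of $K_1'$ and $\partial_xG$ are harmless, since these functions are bounded. Take $\psi=1$ and integrate against $|f_*(z')|\,dz'$. By \eqref{sharp}, \eqref{count2} and \eqref{count3},
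\begin{equation}\label{scalar}
\Big|\int_Ia_z\varphi\,dt\Big|\lesssim L[\varphi].
\end{equation}
Next, let $\varphi=\varphi_z$ and $\psi=\psi_{z'}$ depend on the labels. We apply the Cauchy--Schwarz inequality for the measure $Wm(z)m(z')\,dzdz'$. In Case 2, the square of the first factor is
$$
\iint W\,\varphi_z^\sharp(t_0)^2\,m(z)m(z')\,dz'dz\lesssim L\int[\varphi_z]^2m(z)\,dz,
$$
by \eqref{count2} and \eqref{sharp}. The second factor is bounded in the same way, by symmetry. Cases 1 and 3 are identical, with $[\varphi_z]$ in place of $\varphi^\sharp_z(t_0)$. Hence
\begin{equation}\label{bil}
\Big|\int_I\langle\mathcal B\psi,\varphi\rangle\,dt\Big|\lesssim L\Big(\int[\psi_z]^2m\,dz\Big)^{\frac12}\Big(\int[\varphi_z]^2m\,dz\Big)^{\frac12},
\end{equation}
which is \eqref{form}.

\subsection*{Step 4} We remove the assumption \eqref{boot}. The constant in \eqref{scalar} does not depend on $A$, and \eqref{boot} for one value of $s$ implies it for all smaller values. So there is a constant $C_*$ such that, for $s\le1$,
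$$
sA(6s)\le c_0\quad\Longrightarrow\quad A(s)\le C_*L .
$$
By \eqref{doubling}, $A(6s)\le C'A(s/2)$. Let $c=\min(1,c_0/(C'C_*))$. If $s\le c/L$ and $A(s/2)\le C_*L$, then \eqref{boot} holds, and so $A(s)\le C_*L$. On the other hand, $A(s)\lesssim s\eps^{-2}$ tends to $0$ with $s$. By induction on dyadic scales, \eqref{boot} holds for every $s\le c/L$. The estimates \eqref{scalar} and \eqref{bil} then give the theorem.
\end{proof}

Let $\Phi_{t,t'}$ be the flow of $(v,F)$ from time $t'$ to time $t$. Its differential is governed by $\xi''=a_z\xi$, and $|a_z|\lesssim\eps^{-2}$. By \eqref{scalar}, applied to $\varphi\psi$, and by Proposition \ref{ode},
\begin{equation}\label{lip}
\|D\Phi_{t,t'}\|_{L^\infty}\lesssim L^3e^{CL|t-t'|}.
\end{equation}

\section{Proof of Theorem \ref{main}}

We first bound the solutions of the truncated system, then pass to the limit, and finally compare an arbitrary weak solution with the truncated dynamics.

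\subsection{A priori estimates}

\begin{Prop}\label{apriori}
Let $f$ solve the truncated system with parameter $\eps_0$ and datum $f_0\in\Y$. Then, uniformly in $\eps_0$,
\begin{equation}\label{basic}
\mu(f(t))\le e^{Ct}\mu(f_0),\qquad\|\rho\|_{L^2(0,T;H^{1/4})}\le C_T .
\end{equation}
If $f_0\in H^\ell$, $\ell\ge3$, has compact support, then \eqref{double} holds uniformly in $\eps_0$. In that case the support and the $H^\ell$ norm of $f(t)$ are also bounded on $[0,T]$, uniformly in $\eps_0$.
\end{Prop}

\begin{proof}
The function $|f|$ is transported and its Lebesgue norms are conserved. By \eqref{mom},
$$
\frac{d\mu}{dt}\le3\iint|F|v^2|f|\lesssim\|k_{\eps_0}\ast\rho\|_{L^4}\,\mu^{\frac34}+\mu\lesssim\mu .
$$
The bounds \eqref{mom} also give $\|Ff\|_{L^2_{x,v}}\le C_T$. The second part of \eqref{basic} then follows from Lemma \ref{aver}, applied with $w=1$ to the Fourier transform of $f$ in $x$.

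Let now $f_0$ be regular and compactly supported. Let $R(t)$ be one plus the largest velocity in the support of $f(t)$, and set
$$
\mathcal N(t)=3+R(t)+\|\nabla f(t)\|_{L^\infty}+\|f(t)\|_{H^2}.
$$
This quantity is locally bounded, since the kernel is smooth. Fix an interval $J=[t_0,t_0+T_0]$ with $T_0\le1$, and put $N_0=\mathcal N(t_0)$ and $N=\sup_J\mathcal N$. On $J$ we have $\|\rho\|_{H^2}\lesssim N^{3/2}$. We choose
$$
\eps=\max(\eps_0,cN^{-3}),\qquad L=C\ln N\ge1+\ln\tfrac1\eps,\qquad G=(k_{\eps_0}-k_\eps)\ast\rho .
$$
If $\eps=\eps_0$, then $G=0$. Otherwise, the kernel of $G$ is odd and supported in $[-2\eps,2\eps]$. The embedding $H^1\subset C^{1/2}$ then gives
$$
|G|+|\partial_xG|\le C\eps^{1/2}N^{3/2}\le1
$$
for $c$ small. So \eqref{force} holds on $J$. Outside $J$, we replace $f$ by its continuation under the system truncated at $\eps$, with $G=0$. We may then use \eqref{lip} on $J$.

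Set $Q=N_0Le^{LT_0}$. Since $\|k_\eps\|_{L^1}\lesssim L$, we have on $J$
$$
\|F\|_{L^\infty}\lesssim LR,\qquad\|\partial_xF\|_{L^\infty}\lesssim1+LR\|\nabla f\|_{L^\infty}.
$$
The first inequality gives $R\le N_0e^{CLT_0}$. Together with \eqref{lip}, this yields
\begin{equation}\label{Q}
R+\|D\Phi_{t,t'}\|_{L^\infty}+\|\nabla f\|_{L^\infty}+\|F\|_{W^{1,\infty}}\lesssim Q^C\qquad\text{for }t,t'\in J .
\end{equation}
The second derivatives of the flow solve the linearized equation of the trajectories, with source $(0,\partial_x^2F\,DX\otimes DX)$. We use Duhamel's formula, the identity $f(t)=f(t_0)\circ\Phi_{t_0,t}$ and the preservation of measure. As the source only has to be integrated over the support of $f$, we get
\begin{equation}\label{H2}
\sup_J\|f\|_{H^2}\lesssim Q^C\Big(1+\int_J\|\partial_x^2F\|_{L^2}\Big)\lesssim Q^C\big(1+\|\rho\|_{L^2(J,H^2)}\big).
\end{equation}
By \eqref{Q}, $\|\partial_x^2(Ff)\|_{L^2_{x,v}}\lesssim Q^CN$. Lemma \ref{aver}, applied to $\partial_x^2f$, therefore gives $\|\rho\|_{L^2(J,H^{9/4})}\lesssim Q^CN$. We interpolate with $\|\rho\|_{L^2}\lesssim R^{1/2}$ and insert the result in \eqref{H2}:
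$$
N\lesssim Q^CN^{8/9}\lesssim N_0^C(\ln N)^CN^{CT_0+8/9}.
$$
Fix $T_0$ so that $CT_0\le1/20$. This choice depends only on $K$ and on the conserved $L^1\cap L^\infty$ norm. It follows that $N\le CN_0^C$. By iteration, $\ln\mathcal N(t)\le C_0e^{C_0t}$, which proves \eqref{double} and bounds the support.

In particular, $R$, $\|\nabla f\|_{L^\infty}$ and $\|F\|_{W^{1,\infty}}$ are bounded on $[0,T]$, uniformly in $\eps_0$. Moreover, $\|k_{\eps_0}\ast\rho\|_{H^\ell}\lesssim R^{1/2}\|f\|_{H^\ell}$, and all the derivatives of $K_1\ast\rho$ are bounded. We cut the force off outside the velocity support and apply Moser's commutator inequality. This gives $\frac d{dt}\|f\|_{H^\ell}\le C(T,\ell,f_0)\|f\|_{H^\ell}$, and Gronwall's lemma ends the proof.
\end{proof}

\subsection{Existence}

Let $f^\eps$ be the solution of the truncated system with datum $f_0$. By \eqref{basic} and the equation, a subsequence converges weakly, locally uniformly in time, to some $f\in L^\infty_{\rm loc}(\R_+,\Y)$.

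The densities $\rho^\eps$ are bounded in $L^2(0,T;H^{1/4})$, and $\partial_t\rho^\eps=-\partial_x\int vf^\eps dv$ is bounded in a negative Sobolev space. By the Aubin--Lions lemma, $\rho^\eps\to\rho_f$ in $L^2_{\rm loc}$. The moment bound and the transport of $|f^\eps|$ prevent any loss of mass at infinity. The convergence thus also holds in $L^1((0,T)\times\Omega)$.

By \eqref{symb}, $(k-k_\eps)\ast\rho^\eps\to0$ in $L^2$. Since $k$ has compact support and $K_1$ is bounded, $K_\eps\ast\rho^\eps\to K\ast\rho_f$ in $L^1_{\rm loc}$. This is enough to pass to the limit in the equation. The limit inherits all the bounds of Proposition \ref{apriori}.

\subsection{Uniqueness}

The force of a weak solution is too rough for the usual theory of flows. We therefore use trajectories only for the truncated system. Let $S_t$ be its solution operator, and write $U[f]=(v,K_\eps\ast\rho_f)$.

\begin{Prop}\label{compare}
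There is $T_1>0$, depending only on $K$ and the $L^1\cap L^\infty$ bounds, such that the following holds for $0\le t\le T_1$ and $0<\eps\le1$.
\begin{enumerate}
\item Let $f\in L^\infty(0,t;\Y)$ be weakly continuous and solve
\begin{equation}\label{approx}
\partial_tf+\dive_{x,v}\big(f\,(U[f]+E)\big)=0
\end{equation}
for some vector field $E$. Then
$$
\|f(t)-S_tf(0)\|_\bl\lesssim\eps^{-\frac1{24}}\int_0^t\|E(t')\|_{L^2(|f(t')|)}\,dt' .
$$
\item For $g_0,g_1\in\Y$, one has $\|S_tg_1-S_tg_0\|_\bl\lesssim\eps^{-3}\|g_1-g_0\|_\bl$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix $\theta\in C_c^\infty$ with $|\theta|,|\nabla\theta|\le1$. Given a solution $\bar f$ of the truncated system, let $\Psi$ solve on $[0,t]$ the adjoint of the linearized equation:
$$
\partial_t\Psi+U[\bar f]\cdot\nabla\Psi+\iint K_\eps(x'-x)\,(\bar f\,\partial_v\Psi)(x',v')\,dx'dv'=0,\qquad\Psi(t)=\theta .
$$
The kernel is smooth, so Picard iteration gives a solution with $\|\Psi\|_{W^{2,\infty}}\le C_{\eps,\theta}$. This bound depends on $\bar f$ only through its $L^1$ norm.

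Let $p_z$ be the value of $\partial_v\Psi$ along the trajectory of $\bar f$ with label $z$. Differentiating the equation in $v$ and in $x$, we find
$$
p_z'=-\partial_x\Psi,\qquad p_z''=a_zp_z-(\mathcal Bp)_z .
$$
By Theorem \ref{log}, Proposition \ref{ode} applies to this equation in $L^2(m\,dz)$, with $L=1+\ln\frac1\eps$. Choose $T_1\le1$ so that $L^3e^{CLT_1}\lesssim\eps^{-1/24}$. Any $t'\le t$ may serve as the reference time for the labels. Hence
\begin{equation}\label{adj}
\|\nabla\Psi(t')\|_{L^2(m)}\lesssim\eps^{-\frac1{24}}\qquad\text{if }m\ge|\bar f(t')|\text{ and }\|m\|_{L^1\cap L^\infty}\lesssim1 .
\end{equation}
In particular, $|\mathcal Bp|\lesssim\eps^{-2-1/24}$, and the integral term in the equation for $\Psi$ is $O(\eps^{-1-1/24})$. We treat both as sources and use \eqref{lip}. This gives
\begin{equation}\label{adj2}
\|\Psi(t')\|_{W^{1,\infty}}\lesssim\eps^{-3}.
\end{equation}

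Let now $\tilde f$ solve \eqref{approx} on $[t_1,t]$ with an error $\tilde E$. The difference $g=\tilde f-\bar f$ satisfies
$$
\partial_tg+\dive(gU[\bar f])+\partial_v(\bar f\,K_\eps\ast\rho_g)=-\partial_v(g\,K_\eps\ast\rho_g)-\dive(\tilde f\tilde E).
$$
We test this equation with functions transported by $U[\bar f]$, and use the bound $\|K_\eps\ast\rho_g\|_{W^{1,\infty}}\le C_\eps\|g\|_\bl$. Gronwall's lemma gives Dobrushin's estimate
$$
\sup_{[t_1,t]}\|g\|_\bl\le C_\eps D,\qquad D:=\|g(t_1)\|_\bl+\int_{t_1}^t\|\tilde f\tilde E\|_{L^1}.
$$
Testing instead with $\Psi$, we obtain
\begin{equation}\label{onestep}
\langle g(t),\theta\rangle=\langle g(t_1),\Psi(t_1)\rangle+\int_{t_1}^t\!\iint\tilde f\tilde E\cdot\nabla\Psi+O(C_{\eps,\theta}D^2).
\end{equation}
These test functions are allowed, by a cutoff argument, because all the fluxes are integrable. We get rid of the quadratic remainder by subdivision.

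\smallskip
(1) We may assume that the right-hand side is finite, so that $fE\in L^1$. Take a partition $(t_j)$ of $[0,t]$. We apply \eqref{onestep} on $[t_j,t]$, with $\bar f(t')=S_{t'-t_j}f(t_j)$. The function $\tilde f$ is taken equal to $f$ on $[t_j,t_{j+1}]$ and to $S_{t'-t_{j+1}}f(t_{j+1})$ afterwards. Using \eqref{adj} with $m=|\bar f(t')|+|f(t')|$, we get
\begin{multline*}
\big|\langle S_{t-t_{j+1}}f(t_{j+1})-S_{t-t_j}f(t_j),\theta\rangle\big|\\
\le C\eps^{-\frac1{24}}\int_{t_j}^{t_{j+1}}\|E\|_{L^2(|f|)}+C_{\eps,\theta}\Big(\int_{t_j}^{t_{j+1}}\|fE\|_{L^1}\Big)^2 .
\end{multline*}
We sum over $j$. The sum of the last terms tends to zero with the mesh of the partition.

\smallskip
(2) Let $g_\lambda=(1-\lambda)g_0+\lambda g_1$. We apply \eqref{onestep} and \eqref{adj2} to the truncated solutions with data $g_{j/n}$ and $g_{(j+1)/n}$. The $n$ remainders add up to $O(1/n)$, and we let $n\to\infty$.
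\end{proof}

Let $f$ be any weak solution of \eqref{V} on $[0,T]$. It solves \eqref{approx} with $E=(0,(k-k_\eps)\ast\rho)$. Since $Ff\in L^\infty(0,T;L^2)$, Lemma \ref{aver} shows that $\rho\in L^2(0,T;H^{1/4})$. By \eqref{symb} and \eqref{mom},
$$
\|E\|_{L^2_{t,x}}\le C_T\eps^{1/4},\qquad\|E\|_{L^\infty_tL^4_x}\le C_T .
$$
We separate the velocities at $|v|=R=\eps^{-1/6}$ and use \eqref{mom} once more:
\begin{equation}\label{consist}
\int_0^T\!\iint|E|^2|f|\le C_T\big(R\,\eps^{1/2}+R^{-1}\big)\le C_T\,\eps^{1/6}.
\end{equation}

Let $\tilde f$ be a second weak solution, and set $d(t)=\|f(t)-\tilde f(t)\|_\bl$. We compare both solutions with the truncated dynamics started at a time $t_0$. Proposition \ref{compare} and \eqref{consist} give, for $t\le\min(T_1,T-t_0)$ and all $\eps\in(0,1]$,
\begin{equation}\label{final}
d(t_0+t)\le C_T\big(\eps^{-3}d(t_0)+\eps^{1/24}\big).
\end{equation}
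If $d(t_0)=0$, we let $\eps\to0$. If $0<d(t_0)\le1$, we take $\eps=d(t_0)^{1/4}$. Since $d$ is bounded, we obtain in all cases $d(t_0+t)\le C_T\,d(t_0)^{1/96}$. Finitely many such steps cover $[0,T]$. This proves uniqueness and the stability estimate, and completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{limit}}

It is enough to show that $f^\delta$ satisfies the consistency estimate \eqref{consist}, uniformly in $\delta$, for $\delta^{1/2}\le\eps\le1$.

Let $H$ and $P_r$ be the Fourier multipliers on $\T$ with symbols $-i\sgn n$ and $e^{-r|n|}$. Then $K\ast\rho=\frac12H\rho$. In the variables \eqref{scal}, the Euler equations become
$$
\partial_tf^\delta+\partial_x\big((v+b^\delta)f^\delta\big)+\partial_v(F^\delta f^\delta)=0,
$$
where
\begin{align*}
F^\delta(\cdot,v)&=\frac12\int P_{\delta|v-v'|}Hf^\delta(\cdot,v')\,dv',\\
b^\delta(\cdot,v)&=-\frac\delta2\int\sgn(v-v')\,P_{\delta|v-v'|}f^\delta(\cdot,v')\,dv' .
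\end{align*}
The function $f^\delta$ is transported by a measure preserving flow. With $\rho=\rho_{f^\delta}$, it solves \eqref{approx} with
$$
E=\big(b^\delta,\ F^\delta-K_\eps\ast\rho\big).
$$

\subsection*{Step 1} We bound the moment $\mu=\mu(f^\delta)$. Let $q=MHf^\delta+Mf^\delta$, where the operators act in $x$. The Poisson kernel is dominated by the maximal operator, so
$$
|F^\delta|+\delta^{-1}|b^\delta|\lesssim F^*(t,x):=\int q\,dv\lesssim\Big(\int q^2dv\Big)^{\frac14}\Big(\int v^2q^2dv\Big)^{\frac14}.
$$
The last bound is Carlson's inequality. The operators $H$ and $M$ are bounded on $L^p_x(L^2_v)$ for $1<p<\infty$; for $M$ this is the Fefferman--Stein inequality \cite{St}. We use these bounds with $p=8$ and $p=8/3$. Together with \eqref{mom}, they give
$$
\|F^*\|_{L^4}^4\lesssim\Big\|\int|f^\delta|^2dv\Big\|_{L^4}\Big\|\int v^2|f^\delta|^2dv\Big\|_{L^{4/3}}\lesssim\mu .
$$
As in Proposition \ref{apriori}, it follows that $\mu'\lesssim\mu$. Hence, on $[0,T]$,
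\begin{equation}\label{eb}
\mu+\|F^*\|_{L^4}+\|F^\delta\|_{L^2(|f^\delta|)}+\delta^{-1}\|b^\delta\|_{L^2(|f^\delta|)}\le C_T .
\end{equation}

\subsection*{Step 2} We estimate the high frequencies of the force. Fix $v_0\in\R$ and $n\neq0$. We apply Lemma \ref{aver} to the $n$-th Fourier mode of $f^\delta$, with
$$
w(v)=e^{-\delta|n||v-v_0|},\qquad g=-\widehat{F^\delta f^\delta},\qquad h=-in\,\widehat{b^\delta f^\delta}.
$$
By \eqref{eb}, there is a sequence $(c_n)$, independent of $v_0$, with $\sum c_n^2\le C_T$ and
$$
\|\widehat{F^\delta}(\cdot,n,v_0)\|_{L^2(0,T)}\le c_n\min\Big(|n|^{-\frac14}+\delta|n|^{\frac14},\ (\delta|n|)^{-\frac12}\Big).
$$
The second entry of the minimum comes directly from the Cauchy--Schwarz inequality in $v$. We use the first entry for $|n|\le\delta^{-2}$ and the second one for $|n|>\delta^{-2}$. In both ranges,
\begin{equation}\label{hf}
\|\widehat{F^\delta}(\cdot,n,v_0)\|_{L^2(0,T)}\le2c_n|n|^{-1/4}.
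\end{equation}
The choice $w=1$ gives the same bound for $\hat\rho(\cdot,n)$ when $1\le|n|\le\delta^{-2}$.

\subsection*{Step 3} We estimate $F^\delta(\cdot,v_0)-K_\eps\ast\rho$ in $L^2_{t,x}$, splitting the frequencies at $n_0=\delta^{-2/3}$.

$\bullet$ {\it Frequencies $|n|>n_0$.} By \eqref{hf}, the contribution of $F^\delta$ is $O(\delta^{1/6})$. Since $|\hat K_\eps(n)|\lesssim1/(\eps|n|)$ and $\eps\ge\delta^{1/2}$, so is the contribution of $K_\eps\ast\rho$.

$\bullet$ {\it Frequencies $|n|\le n_0$.} By \eqref{symb} and Step 2, the contribution of $(K-K_\eps)\ast\rho$ is $O(\eps^{1/4})$. For $F^\delta-K\ast\rho$ we use
$$
1-e^{-\delta|n||v-v_0|}\le\delta^{\frac16}(1+|v_0|)^{\frac12}(1+|v|)^{\frac12},
$$
together with $\int(1+|v|)^{1/2}\|f^\delta(\cdot,v)\|_{L^2_x}\,dv\lesssim\mu^{1/2}$.

Since $\delta^{1/6}\le\eps^{1/4}$, these bounds add up to
$$
\|F^\delta(\cdot,v_0)-K_\eps\ast\rho\|_{L^2_{t,x}}\le C_T(1+|v_0|)^{1/2}\eps^{1/4}.
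$$
We use this for $|v_0|\le R=\eps^{-1/6}$. For larger velocities, we combine the bound $|E|\lesssim F^*+|K_\eps\ast\rho|$ with \eqref{mom}. Taking \eqref{eb} into account, we get
$$
\int_0^T\!\iint|E|^2|f^\delta|\le C_T\big(\delta^2+R^2\eps^{1/2}+R^{-1}\big)\le C_T\,\eps^{1/6}.
$$

Therefore \eqref{final} holds for $d(t)=\|f^\delta(t)-f(t)\|_\bl$ and $\delta^{1/2}\le\eps\le1$. The choice $\eps=\min(1,(d(t_0)+\delta)^{1/4})$ gives
$$
d(t_0+t)\le C_T\,(d(t_0)+\delta)^{1/96},\qquad0\le t\le\min(T_1,T-t_0).
$$
Since $d(0)=0$, finitely many iterations prove the theorem.\qed

\end{document}
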